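\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Tr}{Tr}
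\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\vol}{vol}

\title{K3 metrics via hyperk\"ahler quotients:\\
\Large smooth instantons on a flat orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth compact hyperk\"ahler manifolds as hyperk\"ahler quotients of flat affine spaces. The only input is a flat four-torus $T$ and a topological $Z_2$-equivariant vector bundle on it. Tripathy and Zimet proposed to obtain K3 metrics from singular connections on one bundle of rank two; here the connections are smooth and the bundle varies. For any one fixed $T$ and any $n\ge1$, we prove that the resulting metrics are dense, up to scale, among all hyperk\"ahler metrics of $K3^{[n]}$ type. In the K3 case we determine exactly which metrics occur, bound the rank needed to approximate a given metric, and prove an equidistribution theorem. The Calabi--Yau metric of the Fermat quartic is itself such a quotient.
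\end{abstract}

\tableofcontents

\section{Introduction}

Yau's theorem provides a hyperk\"ahler metric in every K\"ahler class on a K3 surface, but says little about what that metric is. More is known in the non-compact world. Kronheimer \cite{Kro} obtains every ALE hyperk\"ahler four-manifold as a quotient of a flat space built from the regular representation of a finite group $\Gamma\subset Sp(1)$. It is natural to ask whether K3 metrics can also be produced from flat data.

Tripathy and Zimet \cite{TZ}, building on \cite{KTZ,TZ0}, propose to do so by replacing $\Gamma$ with a crystallographic group such as $\ZZ^4\rtimes Z_2$. Kronheimer's quotient then becomes a moduli space of equivariant instantons on a rank two bundle over a flat four-torus. They prove that it is a flat orbifold when the moment map parameters vanish. They conjecture \cite[\S2.7]{TZ} that turning on these parameters, which are delta functions at the sixteen fixed points, yields a full-dimensional family of K3 metrics, and they carry out the analogous program for $(\RR^3\times S^1)/Z_2$. In four dimensions the delta functions force the connections to be very singular.

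In this paper we keep the connections smooth and change the bundle instead. The reason to expect something from this is arithmetic. For a finite group, the regular representation spans the null space of a semidefinite form on the representation ring. For $\ZZ^4\rtimes Z_2$ the corresponding form has signature $(4,20)$. It has infinitely many primitive null vectors, and each is a candidate for a four-dimensional quotient. Write $\M(E)$ for the hyperk\"ahler quotient of the affine space of invariant connections on an equivariant bundle $E$. Our main result is that these quotients reach every part of the moduli space, and that the same holds in all dimensions.

\begin{thm*}
Fix a flat four-torus $T$. Every hyperk\"ahler metric on a K3 surface, or on a manifold of $K3^{[n]}$ type, is after rescaling a $C^\infty$ limit of smooth compact quotients $\M(E_k)$, where the $E_k$ are $Z_2$-equivariant bundles on $T$.
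\end{thm*}

No curved metric enters the definition of $\M(E)$. The construction is also not tied to a degenerate limit, in contrast with gluing methods, the expansions of \cite{KTZ,TZ0}, and the recent convergent series of Fu, Liu, Xiao and Yau \cite{FLXY}. For instance, the Ricci-flat metric in the hyperplane class of the Fermat quartic is, up to scale, exactly $\M(E)$ for a bundle on the rectangular torus with sides $1,2,\sqrt2,\sqrt2$.

We should also say what is not obtained. As $T$ varies, our K3 metrics fill out countably many ten-dimensional families in the $58$-dimensional moduli space. A general K3 metric is therefore a limit of our quotients without being one of them, and we do not prove the conjecture of \cite{TZ}, which concerns singular connections. As in that proposal, evaluating the metric requires solving the instanton equation, for which we give no closed formula.

Instanton moduli spaces on a hyperk\"ahler four-manifold have been known to be hyperk\"ahler since the work of Mukai and Itoh \cite{Muk1,Itoh}. Mukai \cite{Muk2} found K3 surfaces as moduli spaces of bundles on other K3 surfaces, but the metric so obtained requires a K3 metric as input. From a flat torus, Braam, Maciocia and Todorov \cite{BMT} obtained one special family of K3 surfaces using $SO(3)$ instantons. Further special K3 surfaces are Albanese fibers of moduli spaces of sheaves on an abelian surface, and Yoshioka \cite[\S4.5]{Yos} identifies these with moduli spaces on the Kummer surface. These are the closest precedents that we know.

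Several ideas in the proofs are borrowed. Our comparison of the orbifold with its resolution is a form of the McKay correspondence (cf.\ \cite{KN}), and our genericity condition is modeled on the walls of Bayer and Macr\`i \cite{BM}. Cyclic isometries were related to moduli of bundles by Mukai \cite{Muk2} and Buskin \cite{Bus}. Homogeneous dynamics was applied to hyperk\"ahler periods by Verbitsky \cite{Ver2}. In physics, it is known that a change of null vector can reinterpret an orbifold conformal field theory as a sigma model on a smooth K3 surface \cite{AM,NW}.

The paper is organized as follows. \S\ref{sec:setup} sets up the quotient and classifies the bundles, and \S\ref{sec:results} states the theorems along with the results that we quote. \S\ref{sec:real} treats the quotient analytically, \S\ref{sec:complex} treats a holomorphic counterpart on the Kummer surface, and \S\ref{sec:duy} identifies the two and computes the periods. Density is proved in \S\ref{sec:dense}. Finally, \S\ref{sec:k3} specializes to K3 and explains how the moment map parameters of \cite{TZ} reappear.

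\medskip
\noindent\textbf{Statement of Results.} We prove the following.
\begin{itemize}
\item Theorem \ref{thm:quot}: under a numerical condition on $E$, the quotient $\M(E)$ is a smooth compact manifold of $K3^{[n]}$ type, with periods linear in those of $T$.
\item Theorem \ref{thm:dense}: for fixed $T$, these metrics are dense.
\item Theorem \ref{thm:exact} and Corollary \ref{cor:fermat}: a necessary and sufficient condition for a K3 metric to be such a quotient, and its application to the Fermat quartic.
\item Theorem \ref{thm:quant}: a polynomial rate of approximation for K3 metrics, and equidistribution for bundles of prime rank.
\end{itemize}

\noindent\textbf{Conventions.}
\begin{itemize}
\item A manifold is of $K3^{[n]}$ type if it is deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface; $n=1$ is allowed. Its $H^2$ carries the Beauville--Bogomolov form. The \emph{period plane} $\Pi\subset H^2(Y,\RR)$ of a hyperk\"ahler metric is the span of its three K\"ahler classes.
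\item Two metrics are \emph{homothetic} if they are isometric after a constant rescaling.
\item A \emph{root} is a lattice vector of square $-2$. The reflection in $b$ is $s_b(x)=x-2(x\cdot b)b/b^2$. The hyperbolic plane is $U$.
\item We suppress the usual Sobolev completions, for which see \cite[\S4.2]{DK}.
\end{itemize}

\section{The Kronheimer construction for arbitrary bundles}\label{sec:setup}

\subsection{General setup}

Let $T=\RR^4/\Lambda$ be an oriented flat torus, with K\"ahler forms $\omega^i$ and complex structures $I^i$, $i=1,2,3$. The group $Z_2$ acts by negation and preserves these. Let $F$ be the set of sixteen fixed points. Let $E$ be a smooth $Z_2$-equivariant Hermitian vector bundle on $T$ of rank $r\ge2$, and fix an invariant unitary connection on $\det E$ with harmonic curvature.

\begin{defn}
Let $\A(E)$ be the space of smooth invariant unitary connections on $E$ inducing the given one on $\det E$. Let $\G(E)$ be the group of invariant unitary automorphisms of determinant one, modulo the scalars $Z_r$.
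\end{defn}

The space $\A(E)$ is affine over $\Omega^1(T,\mathfrak{su}(E))^{Z_2}$. The $I^i$ act on one-forms and make it a flat hyperk\"ahler space, with metric and K\"ahler forms
\begin{equation}\label{eq:forms}
g(a,b)=-\frac1{8\pi^2}\int_T\Tr(a\wedge *b),\qquad
\omega^i_\A(a,b)=-\frac1{8\pi^2}\int_T\Tr(a\wedge b)\wedge\omega^i .
\end{equation}
The action of $\G(E)$ is tri-Hamiltonian. Up to a constant factor its moment maps are $\mu^i(A)=F^0_A\wedge\omega^i$, where $F_A^0$ is the trace-free curvature.

\begin{defn}
An \emph{instanton} is a point of $\mu^{-1}(0)$. It is \emph{irreducible} if its only invariant parallel endomorphisms are scalars. We write
\[
\M^{\irr}(E)\subset\M(E):=\mu^{-1}(0)/\G(E)
\]
for the irreducible locus in the hyperk\"ahler quotient, and $g_E$ for the induced metric.
\end{defn}

Since $H^1(T,\RR)^{Z_2}=0$, any two choices of connection on $\det E$ differ by $i\,df$ with $f$ invariant, and so are gauge equivalent. Hence $\M(E)$ depends only on $T$ and the isomorphism class of $E$. It is unchanged if $E$ is tensored with an equivariant line bundle. When $E$ is the product of $T$ with the regular representation, $\M(E)$ is the flat orbifold of \cite[\S2.5]{TZ}.

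\subsection{The parameter space}

Our parameters are the topological types of $E$, and they are best described on the Kummer surface. Choose a complex structure on $T$ from the twistor sphere. Let $S$ be the minimal resolution of $T/Z_2$, with exceptional curves $C_p$ for $p\in F$, and put $L=H^2(S,\ZZ)$. Then
\[
L_\QQ=H^2(T,\QQ)\oplus\bigoplus_p\QQ C_p,\qquad C_p^2=-2,\qquad x\cdot y=\frac12\int_Tx\wedge y\quad\text{for }x,y\in H^2(T,\QQ).
\]
The lattice $L$ meets the first summand in $2H^2(T,\ZZ)\cong U(2)^3$ and projects onto $H^2(T,\ZZ)$ \cite[Ch.~3 and 14]{Huy}. By continuity, $L$ does not depend on the complex structure or on the flat metric. The metric is recorded by the positive three-plane
\[
\Sigma=\langle\omega^1,\omega^2,\omega^3\rangle\subset H^2(T,\RR)\subset L_\RR .
\]
Every positive three-plane in $H^2(T,\RR)$ comes from a flat metric.

The Mukai lattice is $\tL=\ZZ\oplus L\oplus\ZZ$ with $(r,c,s)\cdot(r',c',s')=c\cdot c'-rs'-r's$. We put $w=(0,0,1)$ and call $\rk u=-u\cdot w$ the rank of $u$. A sheaf or bundle on $S$ has Mukai vector $(\rk,c_1,\rk+\ch_2)$. For $x\in L_\RR$, the map
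\[
e^x(r,c,s)=(r,\;c+rx,\;s+c\cdot x+rx^2/2)
\]
is an isometry of $\tL_\RR$, and it preserves $\tL$ if $x\in L$.

A neighborhood $D_p$ of $C_p$ is a disc bundle in $\OO_{\mathbb P^1}(-2)$. Let $\mathcal R$ be the pullback of $\OO_{\mathbb P^1}(1)$ to $D_p$. Its sections are the odd functions near $p\in T$, just as the sections of $\OO$ are the even ones. Let $m_p$ be the multiplicity of the sign representation in the fiber $E_p$. Trivialize $E$ equivariantly near each $p$, descend it to $S\setminus\bigcup C_p$, and fill in $\OO^{r-m_p}\oplus\mathcal R^{m_p}$ over $D_p$. This gives a bundle $\Phi(E)$ on $S$, whose Mukai vector we call $v(E)$.

The same recipe applies to equivariant holomorphic bundles and to holomorphic families of them. There it is canonical: one pulls back to the blow-up of $T$ at $F$, pushes forward to $S$, and takes invariants.

\begin{lem}\label{lem:top}
We have $v(E)=(r,c,s)$, where
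\[
c=c_1(E)-\frac12\sum_pm_pC_p,\qquad s=r+\frac12\int_T\ch_2(E)-\frac14\sum_pm_p .
\]
In particular $c\cdot C_p=m_p$, and
\begin{equation}\label{eq:vsq}
v(E)^2=-\frac12\int_T\ch_2(\End E)-\frac18\sum_p(r-2m_p)^2 .
\end{equation}
For $r\ge2$, the map $E\mapsto v(E)$ is a bijection from isomorphism classes of equivariant bundles of rank $r$ to vectors $(r,c,s)\in\tL$ with $0\le c\cdot C_p\le r$ for all $p$.
\end{lem}

\begin{proof}
Compute by Chern--Weil theory, using a connection on $E$ that is trivial near $F$ and a connection on $\mathcal R$ that is flat near $\partial D_p$. Each copy of $\mathcal R$ contributes $-\frac12C_p$ to $c_1$ and $\frac12(\frac12C_p)^2=-\frac14$ to $\ch_2$. This gives $c$ and $s$, and \eqref{eq:vsq} follows.

Bundles of rank $r\ge2$ on $S$ are classified by $c_1$ and $c_2$, which are arbitrary. Bundles on $D_p\simeq S^2$ are classified by rank and degree. So every vector in the stated range comes from a bundle of the form $\Phi(E)$. The automorphism group of a complex bundle over $S^2$ is connected, since $\pi_0$ and $\pi_2$ of $GL_r(\mathbb C)$ vanish. An isomorphism $\Phi(E)\to\Phi(E')$ can therefore be deformed to be the identity near each $C_p$, and it then comes from an isomorphism $E\to E'$.
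\end{proof}

\section{Generic bundles}\label{sec:results}

\subsection{Definitions and statement of results}

For $v=(r,c,s)\in\tL$ with $r\neq0$ and $x\in L_\RR$, put
\[
x_v=(0,\;x,\;x\cdot c/r)\in v^\perp\otimes\RR,\qquad \Sigma_v=\{x_v\mid x\in\Sigma\}=(\Sigma\oplus\RR w)\cap v^\perp .
\]
A vector $(r',c',s')$ is orthogonal to $\Sigma_v$ exactly when $rc'-r'c$ is orthogonal to $\Sigma$.

\begin{defn}
A vector $v=(r,c,s)\in\tL$ with $r>0$ and $v^2\ge0$ is \emph{generic} if
\begin{enumerate}
\item[(G1)] $v^2/2<c\cdot C_p<r-v^2/2$ for all $p\in F$, and
\item[(G2)] $u\cdot v>v^2/2$ for all $u\in\tL$ with $u\perp\Sigma_v$, $u^2\ge-2$ and $0<\rk u<r$.
\end{enumerate}
A bundle $E$ is generic if $v(E)$ is.
\end{defn}

Informally, (G1) forbids bubbling and (G2) forbids reducible instantons. Condition (G1) gives $r\ge v^2+2$, so by Lemma \ref{lem:top} each generic vector comes from a unique bundle. Condition (G2) forces $v$ to be primitive, since otherwise $u=v/k$ violates it.

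\begin{ex}\label{ex:three}
Suppose that no prime factor of $r$ divides $c_1(E)$, and that $T$ has no nonzero integral anti-self-dual class, as is the case for a very general flat metric. If $0<r'<r$, the projection of $rc'-r'c$ to $H^2(T,\ZZ)$ is nonzero, so $rc'-r'c$ is not orthogonal to $\Sigma$. Thus (G2) is vacuous. For instance, let $\eta\in H^2(T,\ZZ)$ have $\int\eta^2=-2$. Then $v=(3,\,2\eta-\frac12\sum C_p,\,-2)$ is generic with $v^2=0$. It describes $PU(3)$ instantons of charge $2/3$ on $T$.
\end{ex}

For a primitive $v$ with $v^2=2n-2$, let $H(v)=v^\perp$ if $n\ge2$ and $H(v)=v^\perp/\ZZ v$ if $n=1$. We also write $\Sigma_v$ for its image in $H(v)_\RR$. A \emph{marking} of a manifold $Y$ of $K3^{[n]}$ type is such a vector $v$ together with an isometry $\theta\colon H(v)\to H^2(Y,\ZZ)$. For $n\ge2$ we require $\theta^{-1}$ to lie in Markman's canonical orbit of embeddings, recalled in Fact \ref{fact:torelli}.

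\begin{thm}\label{thm:quot}
Let $E$ be generic, with $v=v(E)$ and $v^2=2n-2$. Then every instanton on $E$ is irreducible, and $\M(E)$ is a compact connected hyperk\"ahler manifold of $K3^{[n]}$ type. It has a marking $(v,\theta)$ for which its K\"ahler classes are $\theta\bigl((\omega^i)_v\bigr)$. In particular its period plane is $\theta(\Sigma_v)$, and if $n=1$ its volume is $\frac12\vol(T)$.
\end{thm}

\begin{thm}\label{thm:dense}
Fix a flat torus $T$, and let $g$ be a hyperk\"ahler metric on a manifold $Y$ of $K3^{[n]}$ type. There are a constant $\lambda>0$, generic bundles $E_k$ on $T$, and diffeomorphisms $f_k\colon Y\to\M(E_k)$ such that $f_k^*g_{E_k}\to\lambda g$ in $C^\infty$.
\end{thm}

For K3 surfaces we can be more precise. An isometry $\phi\colon L_\QQ\to H^2(Y,\QQ)$ is \emph{cyclic of degree $r$} if $\bigl(L+\phi^{-1}H^2(Y,\ZZ)\bigr)/L$ is cyclic of order $r$.

\begin{thm}\label{thm:exact}
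Fix $T$, and let $(Y,g)$ be a hyperk\"ahler K3 surface with period plane $\Pi$. The following are equivalent:
\begin{enumerate}[(i)]
\item $(Y,g)$ is homothetic to $\M(E)$ for a generic $E$;
\item $(Y,g)$ is homothetic to $\M^{\irr}(E)$ for some $E$;
\item there is a cyclic isometry $\phi\colon L_\QQ\to H^2(Y,\QQ)$ with $\phi(\Sigma)=\Pi$.
\end{enumerate}
If (iii) holds, the rank of $E$ in (i) may be taken to be at most the degree of $\phi$.
\end{thm}

\begin{cor}\label{cor:fermat}
Let $P\subset H^2(Y,\ZZ)$ be the smallest primitive sublattice whose real span contains $\Pi$. If $P$ embeds primitively in $U(2)^3$, then $(Y,g)$ is homothetic to $\M(E)$ for a generic bundle $E$ on some flat torus. This applies to the Ricci-flat metric in the hyperplane class of the Fermat quartic, with $T$ the rectangular torus with sides $1,2,\sqrt2,\sqrt2$.
\end{cor}

A K3 metric is determined up to homothety by a point of $\mathfrak M=O(L)\backslash\mathrm{Gr}$, where $\mathrm{Gr}$ is the space of positive three-planes in $L_\RR$. The invariant measure on $\mathrm{Gr}$ induces a probability measure on $\mathfrak M$.

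\begin{thm}\label{thm:quant}
Fix $T$.
\begin{enumerate}[(i)]
\item Let $(Y,g)$ be a hyperk\"ahler K3 surface of volume $\frac12\vol(T)$, and let $k\ge0$ and $\delta<1/6$. For all large $R$ there are a generic $E$ of rank at most $R$ and a diffeomorphism $f\colon Y\to\M(E)$ with $\|f^*g_E-g\|_{C^k}=O(R^{-\delta})$.
\item Let $r$ be an odd prime. Each isotropic line in $L/rL$, apart from a proportion $O(1/r)$ of them, gives rise to a generic bundle of rank $r$ with $v^2=0$. As $r\to\infty$, the resulting K3 metrics equidistribute in $\mathfrak M$.
\end{enumerate}
\end{thm}

\subsection{Preliminary results}

We collect the main results that we quote. An equivariant holomorphic bundle is called (semi)stable if the slope inequality holds for its invariant subsheaves.

\begin{fact}[\cite{Don,Kob}; with a finite group, {\cite[Theorem 1]{Sim}}]\label{fact:duy}
On a compact K\"ahler surface with a $Z_2$ action, a stable equivariant bundle has an invariant Hermitian--Einstein metric. An equivariant bundle with such a metric is semistable, and it is stable if and only if the connection is irreducible. A holomorphic map between Hermitian--Einstein bundles of equal slope is parallel.
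\end{fact}

\begin{fact}\label{fact:sheaves}
Let $S$ be a projective K3 surface, and let $v=(r,c,s)$ with $r>0$ and $c\in\NS(S)$. For an ample class $H$, let $\N_H(v)$ be the moduli space of Gieseker semistable sheaves with Mukai vector $v$, and let $\N_H^{\st}(v)$ be its stable locus.
\begin{enumerate}[(i)]
\item A simple sheaf $\F$ has $v(\F)^2\ge-2$. The space $\N_H^{\st}(v)$ is smooth of complex dimension $v^2+2$ \cite{Muk1}.
\item A family of rational hyperplanes, locally finite in the positive cone, divides the ample cone into chambers. Within a chamber, slope stability and slope semistability of sheaves with vector $v$ do not depend on the polarization \cite[\S4.C]{HL}.
\item Let $H$ lie in a chamber, and let $v$ be primitive with $v^2=2n-2\ge0$. Then $\N_H(v)=\N^{\st}_H(v)$ is a nonempty connected projective manifold of $K3^{[n]}$ type. If $\mathcal Q$ is a quasi-universal family of similitude $\rho$, then
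\[
\theta(y)=\frac1\rho\Bigl[\int_S\ch(\mathcal Q)\sqrt{\mathrm{td}_S}\;y^\vee\Bigr]_{H^2},\qquad (r,c,s)^\vee=(r,-c,s),
\]
is an isometry $H(v)\to H^2(\N_H(v),\ZZ)$ \cite{Muk2,OG}, \cite[\S8]{Yos}.
\item If $v^2=0$ and $\N^{\st}_H(v)$ has a compact component, then that component is all of $\N_H(v)$ \cite{Muk2}, \cite[Theorem 6.1.8]{HL}.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{Ver}, {\cite[Theorem 1.3 and \S9]{Mar}}]\label{fact:torelli}
For $n\ge2$, a manifold $Y$ of $K3^{[n]}$ type carries a deformation-invariant $O(\tL)$-orbit of primitive embeddings $H^2(Y,\ZZ)\to\tL$. For $\N_H(v)$ this orbit contains $\theta^{-1}$. For $n\ge1$, let $\psi\colon H^2(Y,\ZZ)\to H^2(Y',\ZZ)$ be a Hodge isometry that takes a K\"ahler class to a K\"ahler class and, if $n\ge2$, respects these orbits. Then $\psi$ is induced by a biholomorphism.
\end{fact}

\begin{lem}\label{lem:torelli}
Let $(v,\theta)$ and $(v',\theta')$ be markings of hyperk\"ahler manifolds $Y$ and $Y'$ with period planes $\Pi$ and $\Pi'$. If some $\gamma\in O(\tL)$ takes $v$ to $v'$ and $\theta^{-1}\Pi$ to $\theta'^{-1}\Pi'$, then $Y$ and $Y'$ are homothetic.
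\end{lem}

\begin{proof}
Let $\psi=\pm\theta'\gamma\theta^{-1}$, with the sign chosen to match the orientations that the two triples give to $\Pi$ and $\Pi'$. After rescaling and rotating the triple on $Y'$, the map $\psi$ takes one triple of classes to the other. By Fact \ref{fact:torelli} it comes from a biholomorphism matching the K\"ahler classes. This is an isometry by Calabi's uniqueness theorem.
\end{proof}

The last fact combines the local Torelli theorem with the implicit function theorem for the Calabi--Yau equation.

\begin{fact}[\cite{Bea}, {\cite[Ch.~12]{Besse}}]\label{fact:deform}
Let $(Y,g)$ be of $K3^{[n]}$ type with period plane $\Pi$. Then $g$ lies in a smooth family of hyperk\"ahler metrics $g_{\Pi'}$ on $Y$, indexed by the three-planes $\Pi'$ near $\Pi$, such that $g_{\Pi'}$ has period plane $\Pi'$ and its K\"ahler classes have the same square as those of $g$.
\end{fact}

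\section{Moduli space of instantons}\label{sec:real}

This section contains the differential geometry that we need. It is the standard theory applied to $Z_2$-invariant data, and genericity plays no role. For a bundle $V$ of rank $r$ we put
\[
\kappa(V)=\frac1{2r}\ch_2(\End V)=\ch_2(V)-\frac1{2r}c_1(V)^2 .
\]
This class is also defined for $PU(r)$ bundles.

\begin{prop}\label{prop:real}
Let $v=v(E)$.
\begin{enumerate}[(i)]
\item $\M^{\irr}(E)$ is a hyperk\"ahler manifold of real dimension $2v^2+4$, possibly empty.
\item The universal equivariant $PU(r)$ bundle $\mathbb E$ on $T\times\M^{\irr}(E)$ has an invariant connection whose curvature is of type $(1,1)$ for each $I^i$.
\item The K\"ahler forms satisfy $[\omega^i_\M]=-\frac12\int_T\kappa(\mathbb E)\wedge\omega^i$.
\end{enumerate}
\end{prop}

\begin{proof}
At an instanton $A$, consider the invariant part of the elliptic complex
\[
\Omega^0(\mathfrak{su}(E))\xrightarrow{d_A}\Omega^1(\mathfrak{su}(E))\xrightarrow{d_A^+}\Omega^+(\mathfrak{su}(E)).
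\]
The invariant parallel forms $\omega^i$ trivialize $\Lambda^+$, so the Weitzenb\"ock formula gives $H^2\cong H^0\otimes\RR^3$. If $A$ is irreducible, both groups vanish and $A$ has trivial stabilizer. The slice theorem \cite[\S4.2]{DK} then makes $\M^{\irr}$ a manifold with tangent space $\ker(d_A^*\oplus d_A^+)$. This space is quaternionic, and the hyperk\"ahler structure descends \cite{HKLR,Itoh}.

The operator $d_A^*\oplus d_A^+$ is the Dolbeault--Dirac operator of $\End_0E$, from odd forms to even forms, regarded as a real operator. By the equivariant index theorem and \eqref{eq:vsq}, the invariant Euler characteristic of $\End E$ is
\[
\frac12\Bigl(\int_T\ch_2(\End E)+\frac14\sum_p(r-2m_p)^2\Bigr)=-v^2 .
\]
The trivial summand contributes $2$. So $H^1$ has complex dimension $v^2+2$, which proves (i).

Give $\mathbb E$ the connection defined by the Coulomb slices. Let $X,X'$ be tangent to $T$, and let $a,b\in\ker(d_A^*\oplus d_A^+)$. By \cite[\S5.2.3]{DK}, its curvature $\mathbb F$ has components
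\[
\mathbb F(X,X')=F_A^0(X,X'),\qquad \mathbb F(a,X)=a(X),
\]
and $\mathbb F(a,b)$ is a constant multiple of $(d_A^*d_A)^{-1}\sum_\nu[a_\nu,b_\nu]$. All three are unchanged when $I^i$ is applied to both arguments. This proves (ii).

The class $\kappa(\mathbb E)$ is represented by $-\frac1{8\pi^2}\Tr\mathbb F^2$. Since $F_A^0\wedge\omega^i=0$, only the mixed component of $\mathbb F$ contributes to $\int_T\Tr\mathbb F^2\wedge\omega^i$. On $(a,b)$ it gives $-2\int_T\Tr(a\wedge b)\wedge\omega^i$. Comparing with \eqref{eq:forms} proves (iii).
\end{proof}

\section{Moduli space of stable sheaves}\label{sec:complex}

We now pass to holomorphic data, and begin by choosing a complex structure. Let $\ell\in2H^2(T,\ZZ)$. There is an equivariant line bundle with first Chern class $\ell$ and trivial action on the fibers over $F$. Tensoring $E$ with it replaces $v=v(E)$ by $e^\ell v$. The isometry $e^\ell$ preserves ranks and the numbers $c\cdot C_p$, and it takes $x_v$ to $x_{e^\ell v}$. So this operation affects neither genericity nor the assertions of Theorem \ref{thm:quot}.

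In this section and the next we may therefore assume that $\int c_1(E)^2>0$. After rotating the triple, we may also assume that the self-dual part of $c_1(E)$ is a multiple of $\omega^1$. In the complex structure $I^1$, the class $c_1(E)$ then has type $(1,1)$ and positive square. Hence $T$ is an abelian surface, $S$ is projective, and $c\in\NS(S)$.

Let $h$ be the orthogonal projection of $\omega^1$ to $\NS(T)_\RR$. By the Hodge index theorem $h\cdot\omega^1=h^2>0$, so $h$ is an ample real class on $T$. On $S$ it is nef, $h\cdot C_p=0$, and $h\cdot D=\omega^1\cdot D$ for all $D\in\NS(S)$. We use the slope $\mu_h=c_1\cdot h/\rk$ on torsion-free sheaves. As usual, a $\mu_h$-stable sheaf is simple: a nonzero endomorphism has full generic rank, and one applies this after subtracting an eigenvalue. So Fact \ref{fact:sheaves}(i) gives
\begin{equation}\label{eq:mukai}
v(\F)^2\ge-2\qquad\text{for every $\mu_h$-stable sheaf }\F .
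\end{equation}

\begin{prop}\label{prop:complex}
Let $v$ be generic, and let $\F$ be a $\mu_h$-semistable torsion-free sheaf on $S$ with $v(\F)=v$. Then $\F$ is $\mu_h$-stable, and $\F\cong\Phi(\E)$ for an equivariant holomorphic bundle $\E$ on $T$.
\end{prop}

\begin{proof}
\emph{Step 1: $\F$ is stable.} If not, it has a filtration with $k\ge2$ torsion-free $\mu_h$-stable quotients of the same slope as $\F$. Let $u_j=(r_j,c_j,s_j)$ be their Mukai vectors, so that $0<r_j<r$ and $u_j^2\ge-2$. The class $rc_j-r_jc$ is algebraic and orthogonal to $h$. It is therefore orthogonal to all three $\omega^i$, and so $u_j\perp\Sigma_v$. Now (G2) gives $v^2=\sum_ju_j\cdot v>kv^2/2\ge v^2$, which is absurd.

\emph{Step 2: $\F$ is locally free.} If not, it has colength one in a subsheaf of $\F^{\vee\vee}$. That subsheaf is $\mu_h$-stable with vector $v+w$. But $(v+w)^2=v^2-2r<-2$, because $r\ge v^2+2$. This contradicts \eqref{eq:mukai}.

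\emph{Step 3: $\F|_{C_p}\cong\OO^{r-m_p}\oplus\OO(1)^{m_p}$.} Suppose that $\F|_{C_p}$ has a summand $\OO(d)$ with $d\le-1$. The kernel of the surjection $\F\to\OO_{C_p}(d)$ is $\mu_h$-stable, since $h\cdot C_p=0$. Its vector is $v-(0,C_p,d+1)$, which has square
\[
v^2-2\bigl(m_p-r(d+1)\bigr)-2\le v^2-2m_p-2<-2
\]
by (G1). This contradicts \eqref{eq:mukai}. If there is a summand $\OO(d)$ with $d\ge2$, use the surjection $\F^\vee\to\OO_{C_p}(-d)$ instead. The square of the kernel's vector is
\[
v^2-2\bigl(r(d-1)-m_p\bigr)-2\le v^2-2(r-m_p)-2<-2,
\]
which is again a contradiction. So every summand has degree $0$ or $1$, and the total degree is $m_p$.

\emph{Step 4: $\F$ comes from $T$.} On $D_p$ let $\mathcal H=\mathcal Hom(\OO^{r-m_p}\oplus\mathcal R^{m_p},\F)$. Its restriction to $C_p$ is a sum of line bundles of degree at least $-1$. The conormal bundle of $C_p$ is $\OO(2)$, and $H^1(C_p,\mathcal H\otimes\OO(2k))=0$ for all $k\ge1$. So the isomorphism of Step 3 extends to every infinitesimal neighborhood of $C_p$. By the theorem on formal functions, it is the restriction of a section of $\mathcal H$ near $C_p$. This section is an isomorphism near $C_p$. Use it to extend the pullback of $\F$ from $T\setminus F$ across $p$, by a sum of trivial and sign line bundles. The result $\E$ satisfies $\Phi(\E)\cong\F$.
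\end{proof}

The class $h$ is not ample on $S$, so we must compare it with a polarization. The next lemma does not require genericity.

\begin{lem}\label{lem:chamber}
There is a rational ample class $H$, lying in a chamber, with the following property. Among torsion-free sheaves with vector $v$, every $\mu_H$-semistable sheaf is $\mu_h$-semistable, and every $\mu_h$-stable sheaf is $\mu_H$-stable.
\end{lem}

\begin{proof}
The class $h$ is nef with $h^2>0$, and the walls are locally finite in the positive cone. So $h$ lies in the closure of some chamber $\mathcal C$. Take any rational $H\in\mathcal C$. A $\mu_H$-semistable sheaf is semistable for all rational classes in $\mathcal C$, and hence for $h$ by continuity.

Let $\F$ be $\mu_h$-stable, and embed it in a sum of copies of a line bundle $\OO(D)$. For each subsheaf $\F'$ of rank $r'$ with $0<r'<r$, the class $r'D-c_1(\F')$ is effective or zero. This has two consequences. First, $\mu_{H'}(\F')$ is bounded above, uniformly in $\F'$ and in $H'$ ranging over a compact ball $B\subset\mathcal C$. Second, the $h$-degrees of effective classes on $S$ form a discrete subset of $[0,\infty)$, because $h$ is ample on $T$. So there is $\epsilon>0$ with $\mu_h(\F')\le\mu_h(\F)-\epsilon$ for all $\F'$.

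It follows that for small $t>0$ the sheaf $\F$ is slope stable for every class in $h+tB$. This set lies in $\mathcal C$ and contains a rational point. Hence $\F$ is $\mu_H$-stable.
\end{proof}

\section{Equivalence of the moduli spaces}\label{sec:duy}

In this section we prove Theorem \ref{thm:quot}. Fix $H$ as in Lemma \ref{lem:chamber}, and write $\N=\N_H(v)$. An instanton $A$ is a Hermitian--Einstein connection for $I^1$, and so defines an equivariant holomorphic bundle $\E_A$.

\begin{prop}\label{prop:duy}
The assignment $A\mapsto\Phi(\E_A)$ is an open holomorphic embedding $j\colon\M^{\irr}(E)\to\N^{\st}$. Moreover:
\begin{enumerate}[(i)]
\item if $E$ is generic, then $\M(E)=\M^{\irr}(E)$ and $j$ maps onto $\N$;
\item if $v^2=0$ and $\M^{\irr}(E)$ is compact and nonempty, then $v$ is primitive and $j$ maps onto $\N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\E$ be an equivariant holomorphic bundle. Saturated subsheaves of $\Phi(\E)$ correspond bijectively to invariant saturated subsheaves of $\E$, since both are determined away from the exceptional locus. Corresponding subsheaves have the same rank, and their first Chern classes differ by a combination of the $C_p$. Hence $\E$ is (semi)stable if and only if $\Phi(\E)$ is $\mu_h$-(semi)stable. By Fact \ref{fact:duy} and Lemma \ref{lem:chamber}, $j$ is well defined.

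Over a small open set $V\subset\M^{\irr}$, the bundle $\mathbb E$ lifts to a $U(r)$ bundle whose determinant is pulled back from $T$. By Proposition \ref{prop:real}(ii) this is a holomorphic family of equivariant bundles. Applying $\Phi$ gives a holomorphic family on $S\times V$. So $j$ is holomorphic.

Suppose that $\Phi(\E_A)\cong\Phi(\E_{A'})$. By Hartogs' theorem there is an equivariant isomorphism $\E_A\to\E_{A'}$, and it is parallel by Fact \ref{fact:duy}. By irreducibility it is a constant multiple of a unitary map. Its determinant is constant, so after rescaling it lies in $\G(E)$. Thus $j$ is injective. Its source and target are manifolds of the same dimension, so it is an open embedding.

Now let $E$ be generic. For any instanton $A$, the sheaf $\Phi(\E_A)$ is $\mu_h$-semistable, and hence $\mu_h$-stable by Proposition \ref{prop:complex}. So $A$ is irreducible. Conversely, any $\F\in\N$ is $\mu_h$-semistable by Lemma \ref{lem:chamber}. By Proposition \ref{prop:complex} it equals $\Phi(\E)$ with $\E$ stable. By Lemma \ref{lem:top} the underlying smooth equivariant bundle of $\E$ is $E$, and Fact \ref{fact:duy} gives an invariant Hermitian--Einstein connection on it. The induced connection on $\det E$ has harmonic curvature, so a scalar gauge transformation moves our connection into $\A(E)$. This proves (i).

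In case (ii), Fact \ref{fact:sheaves}(iv) shows that $j$ maps onto $\N$, and in particular that $\N=\N^{\st}$. If $v=kv'$ with $v'$ primitive and $k>1$, the sum of $k$ copies of a sheaf in $\N_H(v')$ would be strictly semistable. Such a sheaf exists by Fact \ref{fact:sheaves}(iii), since $H$ may be chosen off the walls of $v'$ as well. So $v$ is primitive.
\end{proof}

\begin{prop}\label{prop:periods}
In both cases of Proposition \ref{prop:duy}, $[\omega^i_\M]=j^*\theta\bigl((\omega^i)_v\bigr)$.
\end{prop}

\begin{proof}
Identify $\M^{\irr}$ with $\N$. Write $c_1(\mathcal Q)=\rho c+c_\N$ with $c_\N\in H^2(\N)$. For $x\in L_\RR$, the definition of $\theta$ gives
\[
\rho\,\theta(x_v)=-\int_S\ch_2(\mathcal Q)\,x+\frac{x\cdot c}{r}\,c_\N=-\int_S\kappa(\mathcal Q)\,x .
\]
The local families $\Phi(\mathbb E)$ glue, up to scalars, to a twisted universal bundle $\mathcal U$ on $S\times\N$. Since its members are simple, $\mathcal Q\cong\mathcal U\otimes\mathcal W$, where $\mathcal W$ is an oppositely twisted bundle of rank $\rho$ pulled back from $\N$. Then $\kappa(\mathcal Q)=\rho\,\kappa(\mathcal U)+r\,\kappa(\mathcal W)$, and so $\theta(x_v)=-\int_S\kappa(\mathcal U)\,x$.

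The class $\omega^i$ is represented by an invariant closed form on $T$ that vanishes near $F$. Away from $F$, the bundle $\End\mathbb E$ is the pullback of $\End\mathcal U$ under a double cover. Hence $\int_S\kappa(\mathcal U)\,\omega^i=\frac12\int_T\kappa(\mathbb E)\wedge\omega^i$, and Proposition \ref{prop:real}(iii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quot}]
By Proposition \ref{prop:duy}(i), $\M(E)$ is biholomorphic to $\N$. By Facts \ref{fact:sheaves}(iii) and \ref{fact:torelli}, it is of $K3^{[n]}$ type and $(v,j^*\theta)$ is a marking. The K\"ahler classes are given by Proposition \ref{prop:periods}. For $n=1$ the volume is $\frac12\,\omega^1\cdot\omega^1=\frac12\vol(T)$.
\end{proof}

\section{Density of the moduli spaces}\label{sec:dense}

We now prove Theorem \ref{thm:dense}. Genericity is not invariant under the relevant isometries of $\tL$, so we first replace it by a condition that is.

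\begin{defn}
A primitive vector $v$ with $\rk v>0$ and $v^2\ge0$ is \emph{admissible} if there is no $u\in\tL\setminus\ZZ v$ with $u\perp\Sigma_v$, $u^2\ge-2$ and $|u\cdot v|\le v^2/2$.
\end{defn}

When $v^2=0$, this says that $\Sigma_v$ is not orthogonal to any root of $H(v)$.

\begin{lem}\label{lem:reduce}
Let $v$ be admissible. There is $\gamma\in O(\tL)$, fixing $\Sigma_v$ pointwise, such that $v'=\gamma v$ is generic, $\Sigma_{v'}=\Sigma_v$, and $\rk v'\le\rk v$.
\end{lem}

\begin{proof}
The space $\Sigma_v^\perp$ has signature $(1,20)$. It contains $v$, $w$, and the roots $(0,C_p,k)$ for all $k\in\ZZ$. The set $\{u^2\ge0\}$ in this space is the union of two closed convex cones. Let $\mathcal P$ be the one containing $-w$. A vector with $u^2\ge0$ and positive rank lies in $\mathcal P$. Any two vectors of $\mathcal P$ pair non-negatively, and two nonzero ones pair to zero only if they are proportional and null.

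Let $\mathcal W$ be the group generated by reflections in the roots of $\tL\cap\Sigma_v^\perp$. It preserves $\mathcal P$, and each $v'\in\mathcal Wv$ satisfies
\begin{equation}\label{eq:nowall}
|u\cdot v'|>v^2/2\quad\text{for all }u\in\tL\setminus\ZZ v'\text{ with }u\perp\Sigma_v\text{ and }u^2\ge-2 .
\end{equation}
Since $v'\in\mathcal P$, its rank is positive unless it is a multiple of $w$. The latter is excluded by \eqref{eq:nowall} with $u=(0,C_p,0)$. Since $v'\perp\Sigma_v$, we also have $\Sigma_{v'}=\Sigma_v$.

Choose $v'=(r,c,s)\in\mathcal Wv$ of minimal rank, and put $m_p=c\cdot C_p$. Reflection in $(0,C_p,k)$ replaces $m_p$ by $2kr-m_p$, and it fixes $r$ and the other $m_q$. So we may assume that $0\le m_p\le r$ for all $p$. Then \eqref{eq:nowall} for $u=(0,C_p,0)$ and $u=(0,C_p,1)$ gives (G1).

Let $u$ be as in (G2). If $u^2\ge0$, then $u\in\mathcal P$, so $u\cdot v'\ge0$. If $u^2=-2$, then $s_uv'=v'+(u\cdot v')u$, and minimality of the rank again gives $u\cdot v'\ge0$. In both cases \eqref{eq:nowall} gives $u\cdot v'>v^2/2$.
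\end{proof}

Let $\mathfrak X$ be the manifold of four-dimensional subspaces of $\tL_\RR$ on which the form is positive semidefinite with one-dimensional radical. The flat torus defines the point $W_0=\Sigma\oplus\RR w$ of $\mathfrak X$.

\begin{lem}\label{lem:mixing}
The orbit of $W_0$ under $O(\tL)$ is dense in $\mathfrak X$.
\end{lem}

\begin{proof}
We use Margulis' thickening argument (see \cite{KM}). Let $G=SO^0(\tL_\RR)$ and $\Gamma=G\cap O(\tL)$, which is a lattice in $G$. The group $G$ is transitive on null lines, and the stabilizer of a null line $\ell$ is transitive on positive three-planes in $\ell^\perp/\ell$. So $G$ is transitive on $\mathfrak X$. The subspace $W_0$ is preserved by $N=\{e^x\mid x\in L_\RR\}$ and by the group $A$ of isometries $a_t(r,c,s)=(e^{-t}r,c,e^ts)$. It therefore suffices to show that $\Gamma NA$ is dense in $G$. Equivalently, we show that $AN\Gamma/\Gamma$ is dense in $G/\Gamma$.

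Let $P^-\subset G$ be the stabilizer of the line through $(1,0,0)$. Its Lie algebra is complementary to that of $N$, and it is not expanded by $\mathrm{Ad}(a_t)$ for $t\ge0$. Given a nonempty open set $O\subset G/\Gamma$, choose a nonempty open set $O'$ and a neighborhood $B$ of $1\in G$ with $B^{-1}O'\subset O$. Choose an open neighborhood $B^-$ of $1\in P^-$ with $a_tB^-a_{-t}\subset B$ for all $t\ge0$.

The set $B^-N\Gamma/\Gamma$ is open, and the flow $a_t$ is mixing on $G/\Gamma$ by the Howe--Moore theorem \cite{HM}. So $a_tbn\Gamma\in O'$ for some $t\ge0$, $b\in B^-$ and $n\in N$. Then $a_tn\Gamma=(a_tba_{-t})^{-1}a_tbn\Gamma$ lies in $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Choose a marking $(v_0,\theta)$ of $Y$, and regard the period plane as a positive three-plane $\Pi\subset v_0^\perp\otimes\RR$. If $n=1$ this involves choosing a lift. For each $u\in\tL\setminus\ZZ v_0$, the planes in $v_0^\perp\otimes\RR$ that are orthogonal to $u$ form a closed nowhere dense set. By Baire's theorem, Fact \ref{fact:deform} and a diagonal argument, we may assume that
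\begin{equation}\label{eq:verygen}
\Pi^\perp\cap\tL=\ZZ v_0 .
\end{equation}

The Lorentzian space $\Pi^\perp$ is spanned by null vectors, so it contains a null vector $w'$ with $w'\cdot v_0\ne0$. Then $W=\Pi\oplus\RR w'$ lies in $\mathfrak X$, and $W\cap v_0^\perp=\Pi$. By Lemma \ref{lem:mixing} there are $\gamma_k\in O(\tL)$ with $\gamma_k^{-1}W_0\to W$. Consequently
\[
\Pi_k:=\gamma_k^{-1}W_0\cap v_0^\perp\longrightarrow\Pi .
\]
The radicals $\RR\gamma_k^{-1}w$ converge to $\RR w'$, so $v_k=\gamma_kv_0$ has nonzero rank for large $k$. Replacing $\gamma_k$ by $-\gamma_k$ if needed, we make this rank positive. Then $\Sigma_{v_k}=W_0\cap v_k^\perp=\gamma_k\Pi_k$.

We claim that $v_k$ is admissible for large $k$. Otherwise, along a subsequence there are $u_k\in\tL\setminus\ZZ v_0$ with $u_k\perp\Pi_k$, $u_k^2\ge-2$ and $|u_k\cdot v_0|\le v_0^2/2$. Let $\bar u_k\in H(v_0)_\RR$ be the orthogonal projection of $u_k$ if $n\ge2$, and its class if $n=1$. Then $\bar u_k^2\ge-2-v_0^2/4$. Moreover $\bar u_k$ lies in the orthogonal complement of $\Pi_k$ in $H(v_0)_\RR$, and these complements converge to a negative definite subspace. So the $\bar u_k$ are bounded, and the $u_k$ take only finitely many values modulo $\ZZ v_0$. One of these values is orthogonal to infinitely many $\Pi_k$, and hence to $\Pi$. This contradicts \eqref{eq:verygen}.

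By Lemma \ref{lem:reduce} we may modify $\gamma_k$, without changing $\Pi_k$, so that $v_k$ is generic. Let $E_k$ be the bundle with $v(E_k)=v_k$. By Theorem \ref{thm:quot} and Lemma \ref{lem:torelli}, $\M(E_k)$ is homothetic to $(Y,g_{\Pi_k})$. The scale factor $\lambda$ is determined by the squares of the K\"ahler classes on the two sides, and these do not depend on $k$. Finally, $g_{\Pi_k}\to g$ in $C^\infty$ by Fact \ref{fact:deform}.
\end{proof}

\section{The K3 case}\label{sec:k3}

\subsection{Cyclic isometries}

Let $v=(r,c,s)$ be primitive with $r>0$ and $v^2=0$. The map $x\mapsto x_v$ induces an isometry $L_\QQ\to H(v)_\QQ$, whose inverse is $(a,y,b)\mapsto y-ac/r$. It identifies the pair $(H(v),\Sigma_v)$ with $(L_v,\Sigma)$, where
\begin{equation}\label{eq:Lv}
L_v=\{\,y-ac/r\mid a\in\ZZ,\ y\in L,\ y\cdot c\equiv as \bmod r\,\}.
\end{equation}
Thus $\M(E)$ has the same period plane as the flat orbifold, and only the integral lattice has changed.

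\begin{proof}[Proof of Theorem \ref{thm:exact}]
Theorem \ref{thm:quot} shows that (i) implies (ii). Assume (ii). Then $v^2=0$ by Proposition \ref{prop:real}(i). By Propositions \ref{prop:duy}(ii) and \ref{prop:periods}, the pair $(H^2(Y,\ZZ),\Pi)$ is isometric to $(L_v,\Sigma)$. The group $(L+L_v)/L$ is contained in the cyclic group generated by $c/r$. This gives (iii).

Assume (iii). Let $r$ be the degree of $\phi$, and put $L'=\phi^{-1}H^2(Y,\ZZ)$. Choose $c\in L$ such that $c/r\in L'$ generates $(L+L')/L$. As $L'$ is even, $s=c^2/2r$ is a multiple of $r$. The null vector $v=(r,c,s)$ is primitive, because $c/r$ has order exactly $r$ modulo $L$. Since $L$ and $L'$ are unimodular,
\[
L\cap L'=(L+L')^*=\{y\in L\mid y\cdot c\equiv0\bmod r\}.
\]
By \eqref{eq:Lv} we get $L_v=(L\cap L')+\ZZ c/r=L'$. So $\phi$ defines a marking of $Y$, with vector $v$, in which the period plane is $\Sigma_v$. The period plane of a K3 metric is orthogonal to no root, so $v$ is admissible. Lemma \ref{lem:reduce}, Theorem \ref{thm:quot} and Lemma \ref{lem:torelli} now give (i), with $\rk E\le r$.
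\end{proof}

Cyclicity can be checked one prime at a time, and reflections provide many examples. Write $L_\ell=L\otimes\ZZ_\ell$ for a prime $\ell$.

\begin{lem}\label{lem:refl}
Let $b_1,\dots,b_m\in L$ be non-null, and let $\sigma=s_{b_1}\cdots s_{b_m}$. If $\ell$ divides at most one of the integers $b_j^2/2$, then $(L_\ell+\sigma^{-1}L_\ell)/L_\ell$ is cyclic, of order dividing $\prod_jb_j^2/2$.
\end{lem}

\begin{proof}
The reflection $s_b$ preserves $L_\ell$ if $\ell\nmid b^2/2$. So the group in question is trivial or isomorphic to $(L_\ell+s_bL_\ell)/L_\ell$ for a single $b=b_j$. The latter is contained in the group generated by $2b/b^2$.
\end{proof}

\subsection{The Fermat quartic}

\begin{proof}[Proof of Corollary \ref{cor:fermat}]
The lattice $P$ is nondegenerate, because its orthogonal complement is negative definite. Embed it primitively in $2H^2(T,\ZZ)\subset L$, and choose the flat metric for which $\Sigma$ is the image of $\Pi$. Put $L'=H^2(Y,\ZZ)$. By Theorem \ref{thm:exact}, it suffices to find a cyclic isometry $L_\QQ\to L'_\QQ$ that is the identity on $P$.

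Let $K$ be the orthogonal complement of $P$ in $L$. For any prime $\ell$, the subspace $K/\ell K$ has dimension at least $16$ in the $22$-dimensional nondegenerate quadratic space $L/\ell L$. So it is not totally singular, and $K_\ell$ contains a vector $y_\ell$ with $y_\ell^2/2$ a unit.

By Witt's theorem there is an isometry $\phi_0\colon L_\QQ\to L'_\QQ$ that is the identity on $P$. Let $\mathcal S$ be the finite set of primes with $\phi_0L_\ell\ne L'_\ell$. Witt's extension theorem also holds for primitive submodules of even unimodular $\ZZ_\ell$-lattices \cite[\S4]{Kne}. So for each $\ell\in\mathcal S$ there is an isometry $\phi_\ell\colon L_\ell\to L'_\ell$ that is the identity on $P$. Composing it with $s_{y_\ell}$ if necessary, we may assume that $\phi_0^{-1}\phi_\ell\in SO(K\otimes\QQ_\ell)$. We can then write
\[
\phi_0^{-1}\phi_\ell=s_{b_{\ell,1}}\cdots s_{b_{\ell,m}},\qquad b_{\ell,j}\in K_\ell ,
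\]
with the same even number $m$ of factors for all $\ell\in\mathcal S$.

Choose non-null $b_1,\dots,b_m\in K$ in turn, by the Chinese remainder theorem. We require $b_j$ to be $\ell$-adically close to $b_{\ell,j}$ for $\ell\in\mathcal S$. We also require $b_j\equiv y_\ell\bmod\ell$ for each $\ell\notin\mathcal S$ dividing some $b_i^2/2$ with $i<j$. Put $\phi=\phi_0s_{b_1}\cdots s_{b_m}$, which is the identity on $P$. For $\ell\in\mathcal S$ we have $\phi L_\ell=L'_\ell$, since this is an open condition and it holds for $\phi_\ell$. At all other primes Lemma \ref{lem:refl} applies. So $\phi$ is cyclic.

The Fermat quartic has transcendental lattice $\langle8\rangle\oplus\langle8\rangle$ \cite[Ch.~3]{Huy}, and its hyperplane class has square $4$. It contains a line, which has degree one and is orthogonal to the transcendental lattice. So the sum $\langle4\rangle\oplus\langle8\rangle\oplus\langle8\rangle$ is primitive, and it equals $P$. Let $x_1,\dots,x_4$ be coordinates of period one on $T$, and write $dx_{ij}=dx_i\wedge dx_j$. The classes
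\[
2(dx_{12}+dx_{34}),\qquad 2(dx_{13}+2\,dx_{42}),\qquad 2(dx_{14}+2\,dx_{23})
\]
are orthogonal in $L$ with squares $4,8,8$, and they span a primitive sublattice of $2H^2(T,\ZZ)$. They are self-dual for the metric $dx_1^2+4dx_2^2+2dx_3^2+2dx_4^2$.
\end{proof}

\subsection{Rate of approximation and equidistribution}

\begin{proof}[Proof of Theorem \ref{thm:quant}(i)]
Identify $H^2(Y,\ZZ)$ with $L$. If $e$ and $e'$ are positive unit vectors, then one of $e\mp e'$ is non-null, and the reflection in it takes $e$ to $\pm e'$. Applying this to orthonormal bases, one vector at a time, we find non-null $\beta_1,\beta_2,\beta_3\in L_\RR$ with $s_{\beta_1}s_{\beta_2}s_{\beta_3}\Sigma=\Pi$.

Fix $\epsilon>0$. For large $t$ we claim that there are $b_j\in L$ with $b_j=t\beta_j+O(t^\epsilon)$ and with the integers $b_j^2/2$ pairwise coprime. Suppose that the $b_i$ with $i<j$ have been chosen, and put $m=\prod_{i<j}|b_i^2/2|=O(t^4)$. By the sieve of Eratosthenes, if an arithmetic progression has difference prime to $m$, then any $C_\epsilon m^{\epsilon/4}$ consecutive terms include one prime to $m$. Write $L=U\oplus L''$ and $b_j=(a,a',y)$, so that $b_j^2/2=aa'+y^2/2$. Choose $y$ by rounding. Then choose $a$ prime to $m$, and finally choose $a'$ so that $aa'+y^2/2$ is prime to $m$. Each choice can be made within $O(t^\epsilon)$ of its target, which proves the claim.

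By Lemma \ref{lem:refl}, $\phi=s_{b_1}s_{b_2}s_{b_3}$ is cyclic of degree $O(t^6)$. The plane $\phi(\Sigma)$ is within $O(t^{\epsilon-1})$ of $\Pi$. By Fact \ref{fact:deform}, the metric $g_{\phi(\Sigma)}$ is within $O(t^{\epsilon-1})$ of $g$ in $C^k$. By Theorem \ref{thm:exact} it is homothetic to $\M(E)$ for a generic $E$ of rank $O(t^6)$, and it is isometric to $\M(E)$ because the volumes agree. Take $t$ to be a small multiple of $R^{1/6}$, with $\epsilon<1-6\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}(ii)]
By Hensel's lemma, an isotropic line $\xi\subset L/rL$ has a generator $c\in L$ with $c^2\equiv0\bmod2r^2$. For $v=(r,c,c^2/2r)$, the lattice \eqref{eq:Lv} is the Kneser neighbor $L_\xi$ of $L$. It depends only on $\xi$, and distinct lines give distinct neighbors.

The number of isotropic lines is asymptotic to $r^{20}$. Discard the $O(r^{19})$ lines that are orthogonal to some $C_p$. Discard also the lines contained in the reduction of $L\cap\Sigma^\perp$; there are $O(r^{18})$ of these, as this lattice has rank at most $19$. For a remaining line, no $u=(r',c',s')$ with $0<r'<r$ is orthogonal to $\Sigma_v$, since $rc'-r'c$ would then be a generator of $\xi$ lying in $\Sigma^\perp$. As in Lemma \ref{lem:reduce}, reflections in the roots $(0,C_p,k)$ move $v$ to a vector with $0<c\cdot C_p<r$, without changing $r$ or $\Sigma_v$. This vector is generic. By Theorem \ref{thm:quot}, the corresponding K3 metric is the point of $\mathfrak M$ defined by $(L_\xi,\Sigma)$.

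It remains to show that these points equidistribute, and for this we may restore the discarded lines. Let $G=SO^0(L_\RR)$ and $\Gamma=G\cap O(L)$. Let $a_r\in G$ act by $\mathrm{diag}(r^{-1},r)$ on a summand $U$ and trivially on its complement, so that $a_rL$ is one of the neighbors. By strong approximation for the spin group, $\Gamma$ is transitive on the isotropic lines of $L/rL$. So the neighbors are the lattices $\gamma a_rL$ with $\gamma\in\Gamma/(\Gamma\cap a_r\Gamma a_r^{-1})$. The corresponding points of $\mathfrak M$ are the $a_r^{-1}\gamma^{-1}\Sigma$, which are the Hecke translates of $\Sigma$ under $\Gamma a_r^{-1}\Gamma$.

We now quote the theorem of Eskin and Oh \cite{EO} (see also \cite{COU}). For an arithmetic subgroup $\Gamma$ of a non-compact almost simple $\QQ$-group, the Hecke translates of any point of $\Gamma\backslash G$ equidistribute as the degree of the Hecke correspondence tends to infinity. Here the degree is asymptotic to $r^{20}$. Projecting to $\mathfrak M$ completes the proof.
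\end{proof}

\subsection{FI parameters revisited}

We close by showing how the moment map (FI) parameters of \cite{TZ} reappear. Choose positive integers $n_p$ with odd sum, and a primitive class $\eta\in H^2(T,\ZZ)$ with $\int\eta^2<0$. Put
\[
b=2\eta-\sum_pn_pC_p,\qquad r=-\frac{b^2}2=\sum_pn_p^2-\int_T\eta^2,\qquad v=(r,b,-1).
\]
Then $v^2=0$, the rank $r$ is odd, and $m_p=2n_p$ lies strictly between $0$ and $r$. By Example \ref{ex:three}, $v$ is generic for a very general flat metric.

By \eqref{eq:Lv}, $L_v$ contains $s_bL$, and the two are equal because both are unimodular. So $s_b$ identifies $H^2(\M(E),\ZZ)$ with $L$, and the K\"ahler classes become
\[
[\omega^i_\M]=\omega^i+\frac{\zeta^i}{r}\,b,\qquad \zeta^i=\int_T\omega^i\wedge\eta .
\]
In particular, $\int_{C_p}\omega^i_\M=2n_p\zeta^i/r$.

The triple $\zeta$ is a moment map parameter in the usual sense, since the instanton equation reads $F_A^+=-\frac{4\pi i}r\,\eta^+\,\mathrm{Id}$. It varies with the flat metric, and it vanishes exactly when $\eta$ is anti-self-dual. At that point the periods are those of the flat orbifold. Turning on $\zeta$ resolves all sixteen singularities, with periods linear in $\zeta$ and in the prescribed ratios $n_p$. The delta functions at the fixed points have thus been traded for one smooth parameter and the isotropy representations of $E$.

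\end{document}
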